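\documentclass{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{Theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}

\newcommand\bbC{\mathbb C}
\newcommand\bbR{\mathbb R}
\newcommand\CH{\mathbb{C}H^n}
\newcommand\RH{\mathbb{R}H^{2n}}
\newcommand\pa{\partial}
\newcommand\db{\overline{\partial}}
\newcommand\Ric{\operatorname{Ric}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\newcommand\Rc{\mathring{R}}
\newcommand\hg{\widehat{g}}
\newcommand\eps{\varepsilon}

\begin{document}

\title[Complex hyperbolic limits of Poincar\'e--Einstein metrics]
{Asymptotically complex hyperbolic Einstein metrics as limits of Poincar\'e--Einstein metrics}
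\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every nondegenerate asymptotically complex hyperbolic Einstein metric is a limit of Poincar\'e--Einstein metrics on the same manifold, with explicit conformal infinities degenerating to the CR structure. If the original metric is strictly stable, so are the new ones, and the Ricci flow reaches them from explicit initial data. This applies to the Cheng--Yau metric of every Stein domain of complex dimension at least two. We also obtain CR manifolds with arbitrarily many topologically distinct Einstein fillings.
\end{abstract}
\maketitle

\tableofcontents

\section*{Introduction}

The study of Einstein metrics with prescribed geometry at infinity has followed two parallel lines. The first starts with the K\"ahler--Einstein metrics of Cheng and Yau \cite{CY} on strictly pseudoconvex domains. It leads to the asymptotically complex hyperbolic (ACH) Einstein metrics \cite{EMM,Biq}, whose boundary value is a CR structure. The second starts with Fefferman and Graham \cite{FG} and concerns the Poincar\'e--Einstein metrics, which are asymptotically real hyperbolic and whose boundary value is a conformal structure. No Monge--Amp\`ere equation is available there. The examples come mostly from perturbation \cite{GL,Biq,Lee}, from symmetry and special geometry \cite{Ped,PP,Hit,CS,LL}, and from gluing such pieces together \cite{MP,Biq2}.

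The Ricci flow is a natural way to look for metrics of either kind. Bahuaud \cite{Bah} showed that it preserves smooth conformal compactness, and Rochon \cite{Roc} that the Ricci--DeTurck flow preserves polyhomogeneous ACH metrics. Convergence results were obtained by Qing, Shi and Wu \cite{QSW} in the real case, by Chau \cite{Chau} for K\"ahler metrics, and by Bamler \cite{Bam} near symmetric spaces. In all these works the type of the geometry at infinity is fixed.

On the boundary, however, the two theories meet. A CR structure with contact form $\theta$ and Levi metric $\gamma$ is the limit, as $\eps\to0$, of the conformal structures
\[
[\theta^2+\eps\gamma].
\]
This is the diabatic limit studied for $\eta$-invariants in \cite{BHR}. It is natural to ask whether the Einstein fillings follow their boundary values. They do for the Berger spheres, whose explicit fillings converge to complex hyperbolic space; see Matsumoto \cite{Mat2}, and also \cite{Ped,Hit,CS} in dimension four. To our knowledge the phenomenon has been established only in explicit families with symmetry. Our main result is that it holds in general. An Einstein metric is called nondegenerate if its Einstein operator $\nabla^*\nabla-2\Rc$ has no $L^2$ kernel, and strictly stable if the $L^2$ spectrum of this operator is positive. See Theorem~\ref{main} for the detailed statement.

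\begin{Theorem}\label{A}
Let $g$ be a nondegenerate ACH Einstein metric on a manifold $X$ of dimension $2n\ge4$, and let $\theta$ be any contact form for its CR infinity. For all small $\eps>0$, there is a Poincar\'e--Einstein metric $g_\eps$ on $X$ with conformal infinity $[\theta^2+\eps\gamma]$, and $g_\eps\to g$ smoothly on compact sets as $\eps\to0$. If $g$ is strictly stable, so is $g_\eps$.
\end{Theorem}

No symmetry or integrability is assumed. The estimates behind Theorem~\ref{A} are uniform down to $\eps=0$ and also control the flow, see Theorem~\ref{flow} and Corollary~\ref{open}.

\begin{Theorem}\label{B}
If $g$ is strictly stable, the normalized Ricci--DeTurck flow starting at an explicit conformally compact metric exists for all time and converges exponentially to $g_\eps$, at a rate independent of $\eps$. The flow also produces an ACH Einstein filling of every CR structure close to that of $g$.
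\end{Theorem}

The metric $g_\eps$ is not uniformly equivalent to $g$. To construct it, we replace the end of $X$ by a layer modelled, near each boundary point, on a Heisenberg invariant Einstein manifold $Z$ which is complex hyperbolic at one end and real hyperbolic at the other. This model belongs to the ansatz of Page and Pope \cite{PP}; in dimension four it was studied by Cort\'es and Saha \cite{CoS}, see also \cite{LL}. As is customary in gluing problems, compare \cite{MP,BR}, the uniform linear estimate is reduced to Liouville theorems on the limit spaces. The main point is the Liouville theorem on $Z$, where solutions have no decay along the Heisenberg group and may grow at the complex hyperbolic end. We prove it by combining a curvature inequality with repeated differentiation along the group.

In the K\"ahler case the hypothesis can be checked by sheaf cohomology, see Theorem~\ref{kahler}. In particular:

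\begin{Theorem}\label{C}
Let $\Omega$ be a smoothly bounded strictly pseudoconvex domain in a Stein manifold of dimension $n\ge2$. Then $\Omega$ carries strictly stable Poincar\'e--Einstein metrics, and its Cheng--Yau metric is a limit of such metrics.
\end{Theorem}

For $n\ge3$ the nondegeneracy needed here is due to Matsumoto \cite{Mat1}, who left the case $n=2$ open. We use his reduction to harmonic forms with improved decay and finish the argument differently. It follows that every complete negative K\"ahler--Einstein metric on a Stein manifold of dimension at least two is a limit of Poincar\'e--Einstein metrics (Corollary~\ref{stein}). The same tools give the nonuniqueness examples for ACH Einstein metrics asked for in \cite[\S4]{Mat3}, see Theorem~\ref{many}.

\begin{Theorem}\label{D}
For all $n\ge2$ and $N\ge1$, there is a Stein domain of dimension $n$ whose CR boundary has strictly stable ACH Einstein fillings on at least $N$ pairwise nonhomeomorphic manifolds.
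\end{Theorem}

We stress that Theorem~\ref{A} says nothing about degenerate metrics, and that it does not assert that all Einstein fillings of $[\theta^2+\eps\gamma]$ arise in this way.

In \S\ref{review} we fix conventions and state the known results that we use. The model $Z$ and the approximate solutions are built in \S\ref{models}, and the linear analysis is in \S\ref{linear}. Theorems~\ref{A} and \ref{B} are proved in \S\ref{nonlinear}, and Theorems~\ref{C} and \ref{D} in \S\ref{complex}.

\section{Review of ACH metrics and of the Einstein operator}\label{review}

Let $X$ be the interior of a compact manifold $\overline X$ of dimension $2n\ge4$, with boundary $M$. Set
\[
\Lambda=2n+2,\qquad \kappa^2=\frac{2n+2}{2n-1}.
\]
All Einstein metrics are normalized by $\Ric(g)=-\Lambda g$. Thus $\CH$ has holomorphic sectional curvature $-4$ and $\RH$ has curvature $-\kappa^2$. We identify the end of $X$ with $[1,\infty)_s\times M$, where $1/s$ is a boundary defining function, and extend $s$ to a smooth function $X\to[\frac12,\infty)$ which is less than $1$ off the end.

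By a CR structure on $M$ we mean a contact distribution $H=\ker\theta$ with a complex structure $J$, not necessarily integrable, such that $\gamma=\frac12d\theta(\cdot,J\cdot)$ is a metric on $H$. Contact forms are always taken with this sign, and $\gamma$ is extended by zero on the Reeb field of $\theta$.

\begin{definition}\label{ach}
A metric $g$ on $X$ is \textbf{ACH} with CR infinity $(H,J)$ if, for some $\delta\in(0,1]$, the tensor
\[
g-\Big(\frac{ds^2}{4s^2}+4s^2\theta^2+2s\gamma\Big)
\]
and all its covariant derivatives have norm $O(s^{-\delta/2})$.
\end{definition}

Up to scale, this is the definition of \cite{Roc}, where the defining function is $(2s)^{-1/2}$. The condition is unchanged when $(\theta,s)$ is replaced by $(e^F\theta,e^{-F}s)$ with $F\in C^\infty(M)$, so any contact form may be used.

\begin{definition}
An Einstein metric $g$ on $X$ is \textbf{Poincar\'e--Einstein} if $s^{-2}g$ extends to a $C^2$ metric on $\overline X$. The class of its restriction to $TM$ is the \textbf{conformal infinity}.
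\end{definition}

Since $\dim X$ is even, a Poincar\'e--Einstein metric with smooth conformal infinity has a $C^\infty$ compactification in suitable collar coordinates \cite[Theorem A]{CDLS}.

For any metric $g$, let $P_g=\Delta_L+2\Lambda$, where $\Delta_L$ is the Lichnerowicz Laplacian on symmetric $2$-tensors. If $g$ is Einstein, then $P_g=\nabla^*\nabla-2\Rc$, with the convention $\Rc g=\Ric$, and Koiso's Weitzenb\"ock formula \cite[12.69]{Bes} gives
\begin{equation}\label{koiso}
\langle P_gh,h\rangle_{L^2}\ge\int\big(\Lambda|h|^2-\langle\Rc h,h\rangle\big)
\end{equation}
for compactly supported $h$. The Einstein metric $g$ is \textbf{nondegenerate} if $P_g$ has no $L^2$ kernel, and \textbf{strictly stable} if $P_g\ge\sigma$ on $L^2$ for some $\sigma>0$. In the latter case, the curvature being bounded, the quadratic form of $P_g$ controls the $H^1$ norm. It therefore stays positive under perturbations of $g$ which are uniformly small in $C^2$.

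We use the following facts from \cite[Chapter I]{Biq}, \cite{GL} and \cite{Lee}; see also the summaries in \cite[\S1]{Mat1} and \cite[\S2]{BH}.

\begin{proposition}\label{known}
\textup{(i)} Let $S=\CH$ and $D=2n$, or let $S$ be $\RH$ rescaled to curvature $-1$ and $D=2n-1$. The indicial operator of $\nabla^*\nabla-2\Rc$ on $S$ is
\[
-\pa_R^2-D\pa_R+C_S,
\]
where $R$ is the distance to a point $o$ and $C_S$ is a nonnegative symmetric matrix. On kernels equivariant under the isotropy group of $o$, written in a parallel frame along a ray, $\nabla^*\nabla-2\Rc$ acts as an ordinary differential operator whose coefficients differ from these by $O(e^{-R})$.

\textup{(ii)} If $g$ is ACH and Einstein, then $P_g:H^2\to L^2$ is Fredholm, and the elements of its kernel are $O(s^{-\nu/2})$ for every $\nu<2n$.
\end{proposition}

\section{Metrics joining the two hyperbolic geometries}\label{models}

For $\zeta\in[0,1]$, put
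\[
f(\zeta)=(n+1)\int_0^1\sigma^n\big(\sigma+(1-\sigma)\zeta\big)^{-3/2}d\sigma.
\]
This function is decreasing and convex, with $f(0)=\kappa^2$, $f(1)=1$ and $f_\zeta(1)=-3/(2n+4)$. Integrating the $\sigma$-derivative of $\sigma^{n+1}(\sigma+(1-\sigma)\zeta)^{-3/2}$ over $[0,1]$ gives
\begin{equation}\label{ode}
(2n-1+3\zeta)f-2\zeta(1-\zeta)f_\zeta=\Lambda.
\end{equation}
With $\tau=\zeta^{-1/2}$, a change of variable gives
\[
f=\Lambda\tau^3(\tau^2-1)^{-n-1}\int_1^\tau(\xi^2-1)^n\xi^{-2}d\xi .
\]
So $f$ is a rational function of $\sqrt\zeta$. Being bounded, it is smooth in $\sqrt\zeta\in[0,1]$.

For $c\in[0,1]$ and $s>0$, define
\[
\zeta=(1+cs)^{-2},\qquad \beta=\sqrt{f(\zeta)},\qquad b=\sqrt{2s+cs^2},\qquad a=\frac{\beta b^2}{1+cs},
\]
and consider the metric
\begin{equation}\label{ansatz}
g_{\theta,c}=\frac{ds^2}{a^2}+a^2\theta^2+b^2\gamma .
\end{equation}
We have $s\le a\le2\kappa s$. For $c=0$, this is the model of Definition~\ref{ach}. For $c>0$, the metric $s^{-2}g_{\theta,c}$ is smooth and nondegenerate up to $1/s=0$, where it induces $\kappa^2\theta^2+c\gamma$.

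Let $dr=ds/a$, denote $r$-derivatives by primes, and set $q=a/b^2$ and $k=b''/b$. Direct differentiation gives
\begin{equation}\label{derivs}
\frac{b'}b=\beta,\quad q=\beta\sqrt\zeta,\quad \zeta'=-2\beta\zeta(1-\zeta),\quad
k=f-\zeta(1-\zeta)f_\zeta,\quad \beta\frac{a'}a=k+q^2 .
\end{equation}
In particular $a'/a$, $b'/b$, $q$ and all their $r$-derivatives are smooth functions of $\sqrt\zeta\in[0,1]$ which do not depend on $c$.

First replace $M$ by the Heisenberg group $\bbR^{2n-2}_x\times\bbR_t$, with
\[
\theta=dt+\vartheta,\qquad \vartheta=\sum_i(x_{2i-1}dx_{2i}-x_{2i}dx_{2i-1}),\qquad \gamma=|dx|^2,
\]
and let $s$ range over $(0,\infty)$, so that $r$ ranges over $\bbR$. For $c=0$ we get $\CH$, with $\zeta\equiv1$. For $c=1$ we get a complete manifold, which we call $Z$, along which $\zeta$ decreases from $1$ to $0$. The remaining solution $\zeta\equiv0$ corresponds to $\RH$, for which we take $a=b=e^{\kappa r}$, $\theta=dt$ and $q=0$. We call $\CH$, $Z$ and $\RH$ the \textbf{three models}, and equip each with the weight $\rho=1/b$.

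\begin{lemma}\label{curv}
The three models are Einstein and satisfy $\Rc\le\Lambda-\frac12$. Hence $P\ge\frac12$ on each of them and on their quotients.
\end{lemma}

\begin{proof}
Let $e_0=\pa_r$ and $e_1=a^{-1}\pa_t$, and let $e_i$, $i\ge2$, be an orthonormal frame of $H$. The slices have sectional curvatures $q^2$ on $e_1\wedge e_i$ and $-3q^2\langle Je_i,e_j\rangle^2$ on $e_i\wedge e_j$. Their principal curvatures are $a'/a$ and $\beta$. Put $k_0=a''/a$ and $m=q(a'/a-\beta)$. By the Gauss and Riccati equations and \eqref{derivs},
\[
K(e_0,e_1)=-k_0,\quad K(e_0,e_i)=K(e_1,e_i)=-k,\quad K(e_i,e_j)=-\beta^2-3q^2\langle Je_i,e_j\rangle^2 .
\]
By the Codazzi equation, the mixed components $R_{01ij}$ and $R_{0i1j}$ are $m$ times those of $\CH$. Together with $U(n-1)$-invariance, this determines the curvature tensor.

Let $w=1-\zeta$. Equation \eqref{ode} reads
\begin{equation}\label{hor}
2k+(2n-3)\beta^2+3q^2=2k+(2n-3w)f=\Lambda,
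\end{equation}
which is the Einstein equation on $H$. Thus $\Ric+\Lambda g=F(r)(dr^2+a^2\theta^2)$ for some function $F$. The contracted Bianchi identity gives $(2n-2)\beta F=0$. So the metric is Einstein, and $k_0=\Lambda-(2n-2)k$.

Let $V$ be the span of $e_0$ and $e_1$. The eigenvalues of $\Rc$ are among the following: $k_0$ on $S^2_0V$; $\beta^2\pm3q^2$ on $S_0^2H$; $k\pm3m$ on $V\otimes H$; and $-\Lambda$ and $2k-k_0$ on the span of $g|_V$ and $g|_H$.

Since $f$ is decreasing, $k\ge f\ge1$. Hence $k_0\le\Lambda-2$, and $\beta^2+3q^2\le\Lambda-2$ by \eqref{hor}. Also by \eqref{hor}, $k\le1+\frac32w$, so
\[
0\le m=\sqrt\zeta\,(k-wf)\le\sqrt{1-w}\,\big(1+\tfrac w2\big)\le1 .
\]
This gives $k+3m\le\frac{11}2\le\Lambda-\frac12$. Finally, $f\ge1+\frac{3w}{2n+4}$ by convexity, so \eqref{hor} gives $2k\le2+\frac{21}{2n+4}$. Therefore
\[
2k-k_0=2nk-\Lambda\le\frac{21n}{2n+4}-2\le\Lambda-\frac12,
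\]
the last inequality being $4n^2-6n+14\ge0$. The bound on $P$ follows from \eqref{koiso}.
\end{proof}

Now let $g$ be an ACH Einstein metric on $X$, with $\theta$ and $\delta$ as in Definition~\ref{ach}. Fix a smooth $\chi:\bbR\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Our approximate solution is
\begin{equation}\label{glued}
\hg_c=\big(1-\chi(\sqrt c\,s)\big)g+\chi(\sqrt c\,s)\,g_{\theta,c},\qquad c\in[0,1].
\end{equation}
Note that $\hg_0=g$. On $X$ we again use the weight $\rho=1/b\le1$, which depends on $c$. Fix $\alpha\in(0,1)$ and $\mu\in(0,\delta)$. We write $C^{j,\alpha}$ for the H\"older spaces of $\hg_c$, and $C^{j,\alpha}_\mu=\rho^\mu C^{j,\alpha}$, with norm $\|\cdot\|_{j,\alpha;\mu}$. Likewise $C^0_\mu$ is the space of continuous tensors with $\|h\|_{0;\mu}=\sup\rho^{-\mu}|h|<\infty$.

\begin{lemma}\label{error}
On the end of $X$, the curvature tensor of $\hg_c$ differs from that of the model with the same value of $\zeta$ by $O(\rho^\delta)$, uniformly in $c$. Moreover, for every $j$,
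\[
\|\Ric(\hg_c)+\Lambda\hg_c\|_{j,\alpha;\mu}\le C_j\,c^{(\delta-\mu)/4}.
\]
\end{lemma}

\begin{proof}
Let $T$ be the Reeb field and $X_i$ a local unitary frame of $(H,\gamma,J)$. The frame $e_0=\pa_r$, $e_1=T/a$, $e_i=X_i/b$ is orthonormal for $g_{\theta,c}$, and
\[
[e_0,e_1]=-\frac{a'}ae_1,\quad [e_0,e_i]=-\beta e_i,\quad [e_1,e_i]=O(a^{-1}),\quad
[e_i,e_j]=-2q\langle Je_i,e_j\rangle e_1+O(b^{-1}).
\]
For $s\ge1$ we have $b\le\sqrt3\,s\le\sqrt3\,a$. So the structure functions differ from those of the model by $O(\rho)$, together with all their derivatives along the frame. The same then holds for the curvature. In particular
\begin{equation}\label{defect}
\Ric(g_{\theta,c})+\Lambda g_{\theta,c}=O(\rho).
\end{equation}
Where $\sqrt c\,s\le2$, we have $\rho\asymp s^{-1/2}$ and $cs\le4/s$, so $g_{\theta,c}-g_{\theta,0}=O(cs)=O(\rho^2)$. Hence $\hg_c-g_{\theta,c}=O(\rho^\delta)$ on the whole end, with all derivatives. Thus $\Ric(\hg_c)+\Lambda\hg_c$ is $O(\rho^\delta)$. It is supported in $\{\sqrt c\,s\ge1\}$, where $\rho\le c^{1/4}$.
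\end{proof}

\begin{lemma}\label{limits}
Let $c_j\in[0,1]$ and $p_j\in X$ satisfy $s(p_j)\to\infty$ and $\zeta(p_j)\to\zeta_\infty$. Then $(X,\hg_{c_j},p_j)$ converges smoothly, in the pointed sense, to $\CH$ if $\zeta_\infty=1$, to $Z$ if $0<\zeta_\infty<1$, and to $\RH$ if $\zeta_\infty=0$. The functions $\rho/\rho(p_j)$ converge to a constant multiple of the weight of the model.
\end{lemma}

\begin{proof}
Since $\hg_c-g_{\theta,c}=O(\rho^\delta)$, we may work with $g_{\theta,c_j}$. Centre Darboux coordinates at the projection of $p_j$ to $M$, so that $\theta=dt+\vartheta$ and $\gamma=\sum\gamma_{il}(x,t)dx_idx_l$, with $\gamma_{il}(0)=\delta_{il}$. By compactness, these charts can be chosen with uniform size and uniform bounds.

Let $r_j,a_j,b_j,q_j$ be the values at $p_j$, and take $r-r_j$, $b_jx$, $a_jt$ as new coordinates. Since $a_j,b_j\to\infty$, their domains exhaust $\bbR^{2n}$. The metric becomes
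\[
dr^2+\frac{a(r_j+r)^2}{a_j^2}(dt+q_j\vartheta)^2+\frac{b(r_j+r)^2}{b_j^2}\sum\gamma_{il}\Big(\frac x{b_j},\frac t{a_j}\Big)dx_idx_l .
\]
By \eqref{derivs}, it converges smoothly to the stated model, written in the same rescaled coordinates. The weight $b_j/b(r_j+r)$ converges as well.
\end{proof}

In particular the metrics $\hg_c$ have uniformly bounded geometry, so local elliptic and parabolic estimates hold with constants independent of $c$. The same computation shows that $Z$ has bounded geometry and converges to $\RH$ as $\rho\to0$.

\section{Decay and vanishing of solutions of the linearized equation}\label{linear}

In this section tensors are complex valued, and $\lambda$ is a complex number with $\Re\lambda\ge0$. We start with the two symmetric models, for which $D$ is as in Proposition~\ref{known}. The argument is the usual one with the Green kernel \cite{Biq,Lee}.

\begin{lemma}\label{symm}
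Let $S$ be $\CH$ or $\RH$, and let $\nu_1,\nu_2\in(0,D)$. If $(P+\lambda)h=0$ on $S$ and $|h|\le C(\rho^{\nu_1}+\rho^{\nu_2})$, then $h=0$.
\end{lemma}

\begin{proof}
In the real case, rescale to curvature $-1$. Fix $o\in S$. By Lemma~\ref{curv}, $P+\lambda$ is invertible on $L^2$. Its Green kernel $G$ with pole at $o$ is equivariant, and lies in $H^1$ away from $o$. By Proposition~\ref{known}, along a ray it solves a linear differential system whose coefficients tend to constants. The characteristic exponents of the limiting system are
\[
-\frac D2\pm\sqrt{\frac{D^2}4+e+\lambda},
\]
where $e\ge0$ runs over the eigenvalues of $C_S$. The square root has real part at least $D/2$. By Perron's theorem on asymptotically constant systems, the exponential growth rate of $(G,\pa_RG)$ is the real part of one of these exponents. Square integrability excludes the plus sign. Hence $|G|=O(e^{-(D-\eta)R})$ for every $\eta>0$.

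The function $\rho^\nu$ is an eigenfunction of the Laplacian with eigenvalue $\nu(D-\nu)$. Its mean over the sphere of radius $R$ about $o$ solves the radial equation, whose limiting exponents are $-\nu$ and $\nu-D$. So the spherical means of $\rho^{\nu_1}+\rho^{\nu_2}$ are $O(e^{-\sigma R})$ for some $\sigma>0$.

By elliptic estimates, $\nabla h$ obeys the same bound as $h$. Let $\chi_R$ be a radial cutoff equal to $1$ on $B_R(o)$ and supported in $B_{R+1}(o)$. Then
\[
|h(o)|=\Big|\int G\cdot[P,\chi_R]h\Big|\le Ce^{-(D-\eta)R}e^{DR}e^{-\sigma R}.
\]
Take $\eta<\sigma$ and let $R\to\infty$.
\end{proof}

This gives improved decay at the ends where $\rho\to0$.

\begin{corollary}\label{decay}
Consider either $Z$, or $(X,\hg_c)$ with $c$ fixed. Put $D=2n$ for $(X,\hg_0)$, and $D=2n-1$ otherwise. Let $L$ be a second order operator with continuous coefficients, which differ from those of $P+\lambda$ by terms tending uniformly to $0$ as $\rho\to0$. Let $\mu<\nu<D$. If $h$ is smooth, and $h=O(\rho^\mu)$ and $Lh=O(\rho^\nu)$ as $\rho\to0$, then $h=O(\rho^\nu)$ as $\rho\to0$.
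\end{corollary}

\begin{proof}
Let $w_j=\rho^\nu+\rho^\mu/j$ and $m_j=\sup_{\rho\le1}|h|/w_j<\infty$. It suffices to show that the nondecreasing sequence $m_j$ is bounded. Suppose it is not, and choose $p_j$ with $|h(p_j)|\ge\frac12m_jw_j(p_j)$. Then $m_j\le C\rho(p_j)^{\mu-\nu}$, so $\rho(p_j)\to0$.

On $\{\rho\le1\}$, the tensors $h_j=h/(m_jw_j(p_j))$ satisfy
\[
|h_j(p_j)|\ge\frac12,\qquad |h_j|\le\Big(\frac{\rho}{\rho(p_j)}\Big)^\mu+\Big(\frac{\rho}{\rho(p_j)}\Big)^\nu,\qquad
|Lh_j|\le\frac C{m_j}\Big(\frac{\rho}{\rho(p_j)}\Big)^\nu .
\]
The pointed limit at $p_j$ is $\CH$ for $(X,\hg_0)$, and $\RH$ otherwise. By local $W^{2,p}$ estimates, a subsequence of $h_j$ converges in $C^1_{\rm loc}$ to a nonzero solution of $(P+\lambda)h_\infty=0$ on the limit. This contradicts Lemma~\ref{symm}.
\end{proof}

We now treat the intermediate model.

\begin{proposition}\label{liouville}
If $(P+\lambda)h=0$ on $Z$ and $|h|\le C\rho^\mu$, then $h=0$.
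\end{proposition}

\begin{proof}
The volume form is $ab^{2n-2}dr\,dx\,dt$, and $dr=-d\rho/(\beta\rho)$. Where $\rho\le1$, we have $a\asymp\rho^{-1}$, and the density is comparable to $\rho^{1-2n}$. Where $\rho\ge1$, we have $a\asymp\rho^{-2}$, and the density is comparable to $\rho^{-2n}$. By Corollary~\ref{decay}, any solution as in the statement satisfies
\begin{equation}\label{fast}
|h|\le C\rho^n\quad\text{where }\rho\le1 .
\end{equation}
By elliptic estimates, a bound on a solution by a power of $\rho$ holds for all its covariant derivatives too.

\smallskip
\emph{Step 1: the result holds if moreover $|h|\le C\rho^{-4n}$ where $\rho\ge1$.}
For $R\ge1$, let $Q_R=\{|x|\le R,\ |t|\le R^2\}\subset Z$ and $E(R)=\int_{Q_R}|h|^2$. Our bounds give $E(R)\le CR^{2n}$. Let $\chi_R$ be a fixed cutoff function of $(x/R,t/R^2)$, equal to $1$ on $Q_R$ and supported in $Q_{2R}$. Then
\[
|d\chi_R|\le C\Big(\frac1{bR}+\frac1{aR^2}\Big)\le\frac{C(1+\rho)^2}R .
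\]
The tensor $\chi_Rh$ lies in $H^1$. Pairing the equation with $\chi_R^2h$, taking real parts and using Lemma~\ref{curv}, we get
\[
\tfrac12E(R)\le\int|d\chi_R|^2|h|^2\le CR^{-2}\int_{Q_{2R}}(1+\rho)^4|h|^2 .
\]
The region $\rho\le R^{1/4}$ contributes at most $CR^{-1}E(2R)$. The rest contributes at most
\[
CR^{2n-2}\int_{R^{1/4}}^\infty\rho^{4-10n}\frac{d\rho}\rho\le CR^{-2}.
\]
So $E(R)\le CR^{-1}E(2R)+CR^{-2}$. Starting from $E(R)=O(R^{2n})$ and iterating $2n+1$ times gives $E(R)=O(R^{-1})$. Since $E$ is nondecreasing, $h=0$.

\smallskip
\emph{Step 2: $h$ is invariant under the centre.}
Regard $h$ as a vector valued function by means of the left invariant frame
\[
\pa_r,\qquad a^{-1}\pa_t,\qquad b^{-1}\big(\pa_{x_i}-\vartheta(\pa_{x_i})\pa_t\big).
\]
Then $P$ is a polynomial in these vector fields, with matrix coefficients depending only on $r$. Let $\tilde h$ be the convolution of $h$ in $t$ with a test function. Each $\pa_t^l\tilde h$ is a solution. It is $O(\rho^\mu)$, since the derivatives can be put on the test function. It is also $O(a^l\rho^\mu)$ by elliptic estimates, hence $O(\rho^{\mu-2l})$ where $\rho\ge1$.

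For large $l$, Step 1 gives $\pa_t^l\tilde h=0$. So $\tilde h$ is a bounded polynomial in $t$, and is therefore independent of $t$. The test function being arbitrary, $\pa_th=0$.

\smallskip
\emph{Step 3: $h$ is invariant under the whole group.}
On functions independent of $t$, the horizontal frame acts as $b^{-1}\pa_{x_i}$. So the equation is now invariant under translations in $x$. We repeat Step 2 with a convolution in $x$. The derivatives of order $l$ in $x$ are both $O(\rho^\mu)$ and $O(\rho^{\mu-l})$, so they vanish for large $l$. Hence the components of $h$ depend only on $r$.

\smallskip
Thus $h$ descends to the quotient of $Z$ by a cocompact lattice of the Heisenberg group. On this complete manifold $h$ lies in $H^1$, by \eqref{fast} and because $\mu<n$. Lemma~\ref{curv} gives $h=0$.
\end{proof}

We can now prove the uniform estimate. From here until the end of \S\ref{nonlinear}, $g$ is nondegenerate. Let $\Sigma=\{\Re\lambda\ge0\}$ if $g$ is strictly stable, and let $\Sigma$ be the ray $(1+i)[0,\infty)$ otherwise. In both cases $P_g+\lambda$ has no $L^2$ kernel for $\lambda\in\Sigma$, because $P_g$ is self-adjoint. We regard $P$ as a closed operator on $C^0_\mu$, with domain $\{h\in C^0_\mu\cap W^{2,p}_{\rm loc}: Ph\in C^0_\mu\}$ for a fixed $p>2n$.

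\begin{theorem}\label{resolvent}
There are $\eta,C>0$ with the following property. If $0\le c\le\eta$ and $g'$ is a smooth metric with $\|g'-\hg_c\|_{C^{2,\alpha}}\le\eta$, then $P_{g'}+\lambda$ is invertible on $C^0_\mu$ for all $\lambda\in\Sigma$, and
\[
\|(P_{g'}+\lambda)^{-1}\|\le\frac C{1+|\lambda|}.
\]
Moreover $P_{g'}:C^{2,\alpha}_\mu\to C^{0,\alpha}_\mu$ has an inverse of norm at most $C$.
\end{theorem}

\begin{proof}
We first prove the a priori estimate. If it fails, there are $c_j\to0$, metrics $g_j'$ with $\|g_j'-\hg_{c_j}\|_{C^{2,\alpha}}\to0$, numbers $\lambda_j\in\Sigma$ and tensors $h_j$ such that
\[
\|h_j\|_{0;\mu}=1,\qquad \|(P_{g_j'}+\lambda_j)h_j\|_{0;\mu}=o(1+|\lambda_j|).
\]
Choose $p_j$ with $|h_j(p_j)|\ge\frac12\rho(p_j)^\mu$, and consider $h_j/\rho(p_j)^\mu$. After passing to a subsequence, we are in one of three cases. In each, local $W^{2,p}$ estimates provide a nonzero limit $h$.

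Suppose that $|\lambda_j|\to\infty$, and multiply the metric by $|\lambda_j|$. Since $|d\log\rho|$ is uniformly bounded, the components of $h$ in an orthonormal frame are bounded solutions of $\nabla^*\nabla h+\lambda h=0$ on Euclidean space, with $|\lambda|=1$ and $\Re\lambda\ge0$. The Fourier transform shows that $h=0$.

Suppose that $\lambda_j\to\lambda$ and that $s(p_j)$ is bounded. Then $(P_g+\lambda)h=0$ on $X$, and $h=O(\rho^\mu)$. Corollary~\ref{decay} gives $h=O(\rho^{n+1})$. The volume density of $g$ is comparable to $\rho^{-2n}$, so $h\in L^2$. Hence $h=0$.

Suppose that $\lambda_j\to\lambda$ and $s(p_j)\to\infty$. By Lemma~\ref{limits}, $h$ solves $(P+\lambda)h=0$ on one of the three models, with $|h|\le C\rho^\mu$. So $h=0$, by Lemma~\ref{symm} or Proposition~\ref{liouville}.

Each case is a contradiction, and the a priori estimate follows.

The operator $\rho^{-\mu}P_{g'}\rho^\mu$ is the sum of $\nabla^*\nabla$, a covariant derivative along a bounded vector field, and a bounded endomorphism. When $\Re\lambda$ is large, we can therefore invert $P_{g'}+\lambda$ by solving Dirichlet problems on an exhaustion and applying the maximum principle to $|\rho^{-\mu}h|^2$. By the a priori estimate, invertibility is an open and closed condition on the connected set $\Sigma$. The last assertion follows from the Schauder estimates.
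\end{proof}

\section{Poincar\'e--Einstein metrics and the Ricci--DeTurck flow}\label{nonlinear}

Given a background metric $g'$, consider the DeTurck operator
\[
\mathcal N(u)=2\Ric(g'+u)+2\Lambda(g'+u)-\mathcal L_W(g'+u),\qquad
W^l=(g'+u)^{ij}\big(\Gamma^l_{ij}(g'+u)-\Gamma^l_{ij}(g')\big).
\]
It is quasilinear and elliptic, and $\mathcal N(u)=\mathcal N(0)+P_{g'}u+\mathcal Q(u)$ with $\mathcal Q(0)=0$. For $g'$ as in Theorem~\ref{resolvent} and small $u,v$, uniformly bounded geometry and $\rho\le1$ give
\begin{equation}\label{quad}
\|\mathcal Q(u)-\mathcal Q(v)\|_{0,\alpha;\mu}\le C\big(\|u\|_{2,\alpha;\mu}+\|v\|_{2,\alpha;\mu}\big)\|u-v\|_{2,\alpha;\mu}.
\end{equation}

\begin{lemma}\label{solve}
There are $\eta,C>0$ with the following property. Let $0\le c\le\eta$, and let $g'$ be a smooth metric with
\begin{equation}\label{small}
\|g'-\hg_c\|_{C^{2,\alpha}}\le\eta,\qquad \|\Ric(g')+\Lambda g'\|_{0,\alpha;\mu}\le\eta .
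\end{equation}
Then there is a smooth $u_\infty$ with $\mathcal N(u_\infty)=0$ and $\|u_\infty\|_{2,\alpha;\mu}\le C\|\mathcal N(0)\|_{0,\alpha;\mu}$. Its DeTurck field $W$ vanishes, and $g'+u_\infty$ is Einstein.
\end{lemma}

\begin{proof}
By Theorem~\ref{resolvent} and \eqref{quad}, the map $u\mapsto-P_{g'}^{-1}(\mathcal N(0)+\mathcal Q(u))$ is a contraction of a ball of the stated radius when $\eta$ is small. Its fixed point is smooth by elliptic regularity. The contracted Bianchi identity for $g'+u_\infty$ gives $\nabla^*\nabla W=\Ric(W)$. The Ricci curvature of this metric is negative for small $\eta$, and $|W|=O(\rho^\mu)$ tends to $0$ at infinity. The maximum principle for $|W|^2$ gives $W=0$.
\end{proof}

If $g'-\hg_c$ has bounded derivatives of all orders, elliptic bootstrapping also gives
\begin{equation}\label{higher}
\|u_\infty\|_{j+2,\alpha;\mu}\le C_j\|\mathcal N(0)\|_{j,\alpha;\mu}\quad\text{for all } j,
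\end{equation}
with constants depending on those bounds but not on $c$.

\begin{theorem}\label{main}
Let $g$ be a nondegenerate ACH Einstein metric on $X$, let $\theta$ be any contact form for its CR infinity, and let $0<\mu<\delta$. For small $\eps>0$, put $c=\kappa^2\eps$. There is a Poincar\'e--Einstein metric $g_\eps$ on $X$ with conformal infinity $[\theta^2+\eps\gamma]$ such that
\[
\|g_\eps-\hg_c\|_{j,\alpha;\mu}\le C_j\,\eps^{(\delta-\mu)/4}\quad\text{for all }j .
\]
In particular $g_\eps\to g$ smoothly on compact sets. If $g$ is strictly stable, then $P_{g_\eps}\ge\sigma$ for some $\sigma>0$ independent of $\eps$.
\end{theorem}

\begin{proof}
By Lemma~\ref{error}, we can apply Lemma~\ref{solve} to $g'=\hg_c$. Set $g_\eps=\hg_c+u_\infty$. This metric is Einstein, and the estimate is \eqref{higher}. The convergence follows since $\hg_c=g$ on $\{s\le c^{-1/2}\}$.

\smallskip
\emph{Regularity at the boundary.}
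Fix $\eps$ and put $y=1/s$, so that $\rho\asymp y$. Call a symmetric tensor $h$ regular if $y^2h$ is smooth on $\overline X$. The metric $\hg_c$ is regular and asymptotically real hyperbolic. The operator $\mathcal N$ preserves regularity, and $\mathcal N(0)=O(y)$ by \eqref{defect}. If $\tilde u=O(y)$ and $h$ are regular and $j\ge1$, then
\[
\mathcal N(\tilde u+y^jh)=\mathcal N(\tilde u)+\kappa^2y^j\big(j(2n-1-j)+C_S\big)h+O(y^{j+1}),
\]
where $C_S$ is the real hyperbolic matrix of Proposition~\ref{known}. The matrix in parentheses is invertible for $0<j<2n-1$. As in \cite{GL}, we thus find a regular $\tilde u=O(y)$, supported near $M$, with $\mathcal N(\tilde u)=O(y^{2n-1})$.

The difference $h=u_\infty-\tilde u$ is $O(y^\mu)$ and solves
\[
Lh=-\mathcal N(\tilde u),\qquad L=\int_0^1D\mathcal N(\tilde u+\tau h)\,d\tau .
\]
The coefficients of $L-P_{\hg_c}$ are $O(y^\mu)$, with all derivatives. Since $\frac52<2n-1$, Corollary~\ref{decay} and the Schauder estimates show that $h$ and all its covariant derivatives are $O(y^{5/2})$. Hence $y^2h$ is of class $C^2$ on $\overline X$ and vanishes on $M$. So $g_\eps$ is Poincar\'e--Einstein, with conformal infinity $[\kappa^2\theta^2+c\gamma]=[\theta^2+\eps\gamma]$.

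\smallskip
\emph{Stability.}
Since $|d\log s|$ is uniformly bounded, there are functions $\chi_1$ supported in $\{s\le c^{-1/2}\}$ and $\chi_2$ supported in $\{s\ge c^{-1/4}\}$, with $\chi_1^2+\chi_2^2=1$ and $|d\chi_i|\le C/|\log c|$. For compactly supported $h$,
\[
\langle P_{g_\eps}h,h\rangle=\sum_i\langle P_{g_\eps}\chi_ih,\chi_ih\rangle-\int\sum_i|d\chi_i|^2|h|^2 .
\]
On the support of $\chi_1$, the difference $g_\eps-g$ tends to $0$ uniformly in $C^2$. If $g$ is strictly stable, the term $i=1$ is therefore at least $\sigma_1\|\chi_1h\|^2$, for a fixed $\sigma_1>0$. On the support of $\chi_2$, Lemmas~\ref{curv} and \ref{error} give $\Rc\le\Lambda-\frac14$ for $g_\eps$ when $\eps$ is small. By \eqref{koiso}, the term $i=2$ is at least $\frac14\|\chi_2h\|^2$. The last integral is $o(1)\|h\|^2$, which completes the proof.
\end{proof}

We turn to the normalized Ricci flow $\pa_tg=-2(\Ric(g)+\Lambda g)$. Its DeTurck form with initial metric $g'$ is
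\begin{equation}\label{deturck}
g(t)=g'+u(t),\qquad \pa_tu=-\mathcal N(u),\qquad u(0)=0 .
\end{equation}
Up to rescaling the metric and time, this is the flow considered in \cite{Roc}.

\begin{theorem}\label{flow}
Suppose that $g$ is strictly stable. There are $\eta,\sigma,C>0$ such that, for $0\le c\le\eta$ and every smooth $g'$ satisfying \eqref{small}, the flow \eqref{deturck} exists for all $t\ge0$ and
\[
\|u(t)-u_\infty\|_{2,\alpha;\mu}\le Ce^{-\sigma t}\|\mathcal N(0)\|_{0,\alpha;\mu}.
\]
In particular, for small $\eps$, the flow starting at $\hg_{\kappa^2\eps}$ converges to $g_\eps$.
\end{theorem}

Taking $c=0$ gives the following dynamical form of Biquard's deformation theorem \cite{Biq}.

\begin{corollary}\label{open}
The set of CR structures on $M$ having a strictly stable ACH Einstein filling on $X$ is open in the $C^\infty$ topology. The nearby fillings are limits of Ricci--DeTurck flows with explicit ACH initial metrics.
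\end{corollary}

\begin{proof}
Let $g$ be such a filling of $(H,J)$. By Gray's theorem, we need only consider structures $(H,J')$ with $J'$ close to $J$. Let $\gamma'$ be the Levi metric of $J'$ for the same form $\theta$, and put
\[
g'=g+2s\chi(s)(\gamma'-\gamma).
\]
As $J'\to J$, we have $g'\to g$ in every unweighted $C^j$ norm, so $\mathcal N(0)\to0$ in these norms. By \eqref{defect} applied to $J'$, the tensor $\mathcal N(0)$ and its derivatives are also $O(\rho^\delta)$, uniformly in $J'$. Since $\mu<\delta$, it follows that $\|\mathcal N(0)\|_{0,\alpha;\mu}\to0$.

So Theorem~\ref{flow} applies. The limit $g'+u_\infty$ is ACH with CR infinity $(H,J')$, by \eqref{higher}. It is strictly stable because it is uniformly $C^2$ close to $g$.
\end{proof}

By \cite{BH}, these limits are polyhomogeneous in a suitable gauge.

\begin{proof}[Proof of Theorem~\ref{flow}]
Write $P=P_{g'}$. By a Neumann series, the bound of Theorem~\ref{resolvent} extends to the region $\Re\lambda\ge-2\sigma(1+|\Im\lambda|)$, for a uniform $\sigma>0$. Hence $-P$ generates an analytic semigroup on $C^0_\mu$ with $\|e^{-tP}\|\le Ce^{-2\sigma t}$, see \cite[Chapter 2]{Lun}.

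For $j=0,2$, define
\[
|||v|||_j=\sup_{T\ge0}e^{\sigma T}\|\rho^{-\mu}v\|_{C^{j,\alpha}([T,T+1]\times X)},
\]
using parabolic H\"older norms. In bounded geometry, the problem $(\pa_t+P)v=F$, $v(0)=v_0$ is uniquely solvable in these weighted H\"older spaces on finite time intervals. Duhamel's formula bounds $e^{\sigma t}\|v(t)\|_{0;\mu}$ by $C(\|v_0\|_{0;\mu}+|||F|||_0)$. The local parabolic Schauder estimates then give
\begin{equation}\label{par}
|||v|||_2\le C\big(\|v_0\|_{2,\alpha;\mu}+|||F|||_0\big).
\end{equation}
For $v=u-u_\infty$, equation \eqref{deturck} becomes
\[
(\pa_t+P)v=\mathcal Q(u_\infty)-\mathcal Q(u_\infty+v),\qquad v(0)=-u_\infty .
\]
Estimate \eqref{quad} holds for the parabolic norms on each interval $[T,T+1]$. Together with \eqref{par}, it shows that for small $\eta$ this equation is solved by contraction in a ball $|||v|||_2\le C\|u_\infty\|_{2,\alpha;\mu}$.
\end{proof}

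\section{The case of K\"ahler--Einstein metrics}\label{complex}

Let $\Omega$ be a relatively compact domain with smooth strictly pseudoconvex boundary in a complex manifold of dimension $n\ge2$. Assume that the canonical bundle $K$ has a metric of positive curvature near $\overline\Omega$. Then $\Omega$ has a unique complete K\"ahler--Einstein metric $g$, the Cheng--Yau metric, which is ACH with the natural CR structure at infinity \cite{CY,LM,vC}.

Let $\phi>0$ be a defining function of $\Omega$, let $\omega_0$ be a K\"ahler form near $\overline\Omega$, and let $\omega$ be the K\"ahler form of $g$. Then $s\asymp1/\phi$, and $\omega$ is uniformly equivalent to $A\omega_0-i\pa\db\log\phi$ for large $A$. In particular $\omega^n\asymp\phi^{-n-1}\omega_0^n$, and on the holomorphic cotangent bundle $T^*$ we have
\begin{equation}\label{norms}
C^{-1}\phi^2|\cdot|_0^2\le|\cdot|_g^2\le C\phi\,|\cdot|_0^2 .
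\end{equation}

\begin{theorem}\label{kahler}
If $H^{n-1}(\Omega,K\otimes T^*)=0$, then the Cheng--Yau metric is strictly stable.
\end{theorem}

In a Stein manifold, $K$ has a metric of positive curvature near $\overline\Omega$, and the cohomology vanishes by Cartan's Theorem B. So Theorem~\ref{C} follows from Theorems~\ref{kahler} and \ref{main}.

\begin{example}
Theorem~\ref{C} gives strictly stable Poincar\'e--Einstein metrics on the interiors of the following manifolds.
\begin{enumerate}
\item Every compact almost complex manifold of dimension $2n\ge6$ built from handles of index at most $n$ \cite{Eli}.
\item The disc cotangent bundle of every closed manifold of dimension at least two.
\item The Milnor fibres of isolated hypersurface singularities of dimension at least two, including those bounded by exotic spheres.
\item Four-manifolds with any prescribed finitely presented fundamental group \cite{Gom}, and infinite families of homeomorphic but pairwise nondiffeomorphic simply connected four-manifolds \cite{AEMS}.
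\end{enumerate}
\end{example}

One can also remove all assumptions on the geometry at infinity. The next statement covers, for instance, the bounded symmetric domains of higher rank.

\begin{corollary}\label{stein}
Let $Y$ be a connected Stein manifold of dimension $n\ge2$ with a complete K\"ahler metric $g$ such that $\Ric(g)=-\Lambda g$. There are domains $\Omega_j$ exhausting $Y$ and strictly stable Poincar\'e--Einstein metrics on $\Omega_j$ which converge to $g$ smoothly on compact sets.
\end{corollary}

\begin{proof}
Exhaust $Y$ by smoothly bounded strictly pseudoconvex domains $\Omega_j$, with Cheng--Yau forms $\omega_j$. By Theorem~\ref{C} and a diagonal argument, it suffices to show that $\omega_j\to\omega$. We follow the Schwarz lemma argument of Cheng and Yau.

The function $u_j=\log(\omega_j^n/\omega^n)$ satisfies $\omega_j=\omega+\Lambda^{-1}i\pa\db u_j$ and tends to $+\infty$ at $\pa\Omega_j$. Looking at its minimum gives $u_j\ge0$. The arithmetic--geometric mean inequality then gives
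\[
\operatorname{tr}_\omega i\pa\db u_j\ge n\Lambda(e^{u_j/n}-1)\ge\frac{\Lambda}{2n}u_j^2 .
\]
Let $d$ be the $g$-distance to a fixed point, and suppose that $\overline B_R\subset\Omega_j$, with $R\ge1$. At the maximum of $(1-d^2/R^2)^2u_j$ over $B_R$, the Laplacian comparison theorem and Calabi's trick bound this function by $C/R$. Hence $u_j\to0$ locally uniformly.

Savin's theorem \cite{Sav} says that a uniformly small solution of a smooth elliptic equation admitting the zero solution is small in $C^{2,\alpha}$ in the interior. We apply it to $(\omega+\Lambda^{-1}i\pa\db u)^n=e^u\omega^n$. With the Schauder estimates, it gives $u_j\to0$ smoothly on compact sets.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{kahler}]
We begin as in \cite{Mat1}. By Koiso \cite{Koi}, see also \cite[\S12.J]{Bes}, $P_g$ preserves the Hermitian and the anti-Hermitian tensors. On the former, viewed as $(1,1)$-forms, it is the Hodge Laplacian plus $2\Lambda$. On the latter, viewed as $(0,1)$-forms with values in the holomorphic tangent bundle, it is a positive multiple of the $\db$-Laplacian. So $P_g\ge0$. By Proposition~\ref{known}(ii), it remains to show that its $L^2$ kernel is trivial.

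An element of this kernel is anti-Hermitian. The conjugate linear Hodge star turns it into an $L^2$ form $\xi$ of type $(n,n-1)$ with values in $T^*$. Since $g$ is complete, $\db\xi=0$ and $\db^*\xi=0$, and it suffices to write $\xi$ as $\db$ of an $L^2$ form. By Proposition~\ref{known}(ii), $|\xi|_g^2=O(\phi^{2n-1/2})$. As $n\ge2$,
\begin{equation}\label{gain}
\int_\Omega\phi^{-1}|\xi|_g^2\,\omega^n\le C\int_\Omega\phi^{n-5/2}\,\omega_0^n<\infty .
\end{equation}

Let $E\subset\Omega$ be the exceptional set, that is, the union of the compact analytic sets of positive dimension. It is compact and analytic, and empty in the Stein case. By hypothesis, $\xi=\db v$ for a smooth form $v$. Cutting off $v$, we get a compactly supported $v_0$ such that $\xi_1=\xi-\db v_0$ vanishes near $E$.

By \cite{CM}, applied to a slightly larger domain, there is a plurisubharmonic function $\psi\le-1$ near $\overline\Omega$ which is smooth off $E$, equals $-\infty$ on $E$, and satisfies $i\pa\db\psi\ge\omega_0$. Give $T^*$ the Hermitian metric $\phi\,e^{-A\psi}|\cdot|_0^2$ over $\Omega\setminus E$. Its curvature is that of $|\cdot|_0$ plus
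\[
(Ai\pa\db\psi-i\pa\db\log\phi)\otimes\operatorname{Id}.
\]
For large $A$, it is therefore bounded below, in the sense of Nakano, by a positive multiple of $\omega\otimes\operatorname{Id}$.

Let $\|\cdot\|_*$ be the $L^2$ norm defined by this metric on $T^*$ and by $\omega$ on forms and volume. Since $\psi$ is bounded on the support of $\xi_1$, the first inequality of \eqref{norms} and \eqref{gain} give $\|\xi_1\|_*<\infty$. The manifold $\Omega\setminus E$ has the complete K\"ahler metric $\omega-i\pa\db\log(-\psi)$. So the H\"ormander--Demailly theorem for $(n,q)$-forms \cite[Theorem VIII.6.1]{Dem} applies, with $q=n-1\ge1$. It gives $v_1$ on $\Omega\setminus E$ with $\db v_1=\xi_1$ and $\|v_1\|_*<\infty$.

By the second inequality of \eqref{norms} and $\psi\le-1$, the form $v_1$ is square integrable for $g$. In particular, the equation $\db v_1=\xi_1$ extends across $E$ \cite[Lemma VIII.7.3]{Dem}. Thus $\xi=\db(v_0+v_1)$ with $v_0+v_1\in L^2$, and $\xi=0$.
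\end{proof}

We finish by applying Theorem~\ref{kahler} to domains which are not Stein.

\begin{theorem}\label{many}
For $n\ge2$ and $N\ge1$, there are compact manifolds $\overline X_0,\dots,\overline X_N$ of dimension $2n$, with pairwise distinct Euler characteristics, such that $\overline X_N$ is a Stein domain and its CR boundary has a strictly stable ACH Einstein filling on each $X_j$. For every contact form $\theta$ and all small $\eps>0$, the conformal class $[\theta^2+\eps\gamma]$ has a strictly stable Poincar\'e--Einstein filling on each $X_j$.
\end{theorem}

\begin{proof}
Let $d=n+2$. For small nonzero numbers $t_1,\dots,t_N$, to be chosen successively, set
\[
V_j=\Big\{(z,w)\in\bbC^n\times\bbC\ :\ z_1^d+\dots+z_n^d=\prod_{l=1}^j\big((w-l)^d-t_l\big)\prod_{l=j+1}^N(w-l)^d\Big\}.
\]
The singular points of $V_j$ are the points $(0,l)$ with $j<l\le N$. Near each of them, $V_j$ is biholomorphic to the cone over the Fermat hypersurface $E\subset\mathbb P^n$ of degree $d$. Fix a large ball $B$ containing these points, with boundary transverse to $V_0$. Let $X_j$ be the blow-up of $V_j\cap B$ at its singular points. It is smooth with strictly pseudoconvex boundary, and $X_N$ is Stein.

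\smallskip
\emph{Each $X_j$ has a strictly stable Cheng--Yau metric.}
Put $L=\mathcal O_E(1)$, which is the conormal bundle of each exceptional divisor. By adjunction, $K_E=L$, and $K=K_{X_j}$ is the bundle of $-2$ times the total exceptional divisor. So $K$ has a metric of positive curvature near $\overline X_j$.

Since $V_j\cap B$ is Stein, the Leray spectral sequence and the theorem on formal functions reduce the vanishing of $H^{n-1}(X_j,K\otimes T^*)$ to that of
\[
H^{n-1}\big(E,(K\otimes T^*)|_E\otimes L^l\big),\qquad l\ge0 .
\]
We have $K|_E=K_E\otimes L$ and an exact sequence $0\to L\to T^*|_E\to T_E^*\to0$. By Serre duality, it is enough that $H^0(E,L^{-l-2})=0$ and $H^0(E,T_E\otimes L^{-l-1})=0$. The first is clear. The second holds because $L$ has nonzero sections, while $E$ has no nonzero holomorphic vector field, $K_E$ being ample. So Theorem~\ref{kahler} applies.

\smallskip
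\emph{Choice of the $t_j$.}
Suppose that the CR manifold $\pa X_j$ has a strictly stable filling on each of $X_0,\dots,X_j$. This holds for $j=0$. As $t_{j+1}\to0$, the CR manifold $\pa X_{j+1}$ converges smoothly to $\pa X_j$. By Corollary~\ref{open}, for small $t_{j+1}$ it still has strictly stable fillings on $X_0,\dots,X_j$. It also has its Cheng--Yau filling on $X_{j+1}$. This completes the induction.

\smallskip
\emph{Topology.}
For small $t_{j+1}$, the manifold $X_{j+1}$ is obtained from $X_j$ by replacing a disc bundle over $E$ with the Milnor fibre $F$ of the cone. Hence the Euler characteristics satisfy $e(X_j)=e(X_0)+j(e(F)-e(E))$. Since $F$ is a $d$-fold cover of $\mathbb P^n\setminus E$, we have $e(F)=d(n+1-e(E))$. The equality $e(F)=e(E)$ would then force $n+3$ to divide $(n+1)(n+2)$, which is false. So the $e(X_j)$ are distinct.

The last assertion follows by applying Theorem~\ref{main} to each of the $N+1$ fillings.
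\end{proof}

\end{document}
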